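\documentclass{article}

\usepackage{amssymb, amsmath}
\newcommand \M {{\cal M}}
\newcommand \R {{\cal R}}
\newcommand \Y {{\cal Y}}
\newcommand \F {{\cal F}}
\newcommand \A {{\cal A}}
\newcommand \RR {{\mathbb R}}
\newcommand \CC {{\mathbb C}}
\newcommand \la {\lambda}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem {lemma} {Lemma}
\newtheorem {theorem} {Theorem}
\newtheorem {proposition} {Proposition}
\newtheorem {corollary} {Corollary}

\begin{document}
\title{An asymptotic expansion for the number of periodic orbits of the
Teichm{\"u}ller flow on affine invariant manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper counts periodic orbits of the Teichm{\"u}ller flow with an explicit
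power saving in the remainder. The count is valid on Veech's space of zippered
rectangles, on the connected components of strata of abelian and quadratic
differentials, and on all $SL(2,\RR)$-orbit closures.

Let $\M$ be an affine invariant manifold of surfaces of area one, let $h$ be the
complex dimension of the cone over $\M$, and let $\rho$ be its rank. The
definitions, which cover all the examples just named, are given in the next
section. For a stratum of abelian differentials of genus $g$ with $n$ zeros,
$h=2g+n-1$ and $\rho=g$. Let $\ell(\gamma)$ be the least period of a periodic
orbit $\gamma\subset\M$, and write
$$
\Pi(T)=\#\{\gamma:\ell(\gamma)\leq T\},\qquad
\zeta(s)=\prod_\gamma(1-e^{-s\ell(\gamma)})^{-1},\qquad
\li(e^{sT})=\int_1^T\frac{e^{st}}t\,dt.
$$

\begin{theorem}
\label{main}
Let $\M$ be an affine invariant manifold, and let $\epsilon>0$.
\begin{enumerate}
\item The product $\zeta(s)$ converges for $\re s>h$ and extends meromorphically
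to $\re s>h-1$. It has a simple pole at $s=h$ and no other zeros or poles with
$\re s\geq h$. In the half-plane $\re s\geq h-1+\epsilon$ it has finitely many
zeros and poles, and there $\zeta'(s)/\zeta(s)=O(|\im s|^{2\rho-1+\epsilon})$ as
$|\im s|\to\infty$.
\item Let $s_1,\dots,s_J$ be the zeros and poles of $\zeta$ with
$h-\frac1{2\rho}<\re s_j<h$, and let $\nu_j$ be the order of $1/\zeta$ at $s_j$.
Then
$$
\Pi(T)=\li(e^{hT})+\sum_{j=1}^J\nu_j\li(e^{s_jT})
+O\bigl(e^{(h-\frac1{2\rho}+\epsilon)T}\bigr).
$$
\end{enumerate}
In particular, $\Pi(T)=\li(e^{hT})+O(e^{(h-\kappa)T})$ for some $\kappa>0$.
\end{theorem}

{\bf Remark.} For the modular surface, $h=2$ and $\zeta$ has infinitely many poles
on the line $\re s=1$. Thus the finiteness statement cannot be extended to a
larger half-plane. In rank one the remainder is $e^{(h-1/2+\epsilon)T}$, which for
$h=2$ is Selberg's $x^{3/4+\epsilon}$ with $x=e^{2T}$. Summing over strata gives
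$\li(e^{(6g-6)T})+O(e^{(6g-6-\kappa)T})$ for the number of periodic orbits over
the moduli space of curves of genus $g\geq2$.

Now let $\R$ be a Rauzy class on $m$ symbols and $\Omega_0(\R)$ Veech's space of
zippered rectangles. A periodic orbit in $\Omega_0(\R)$ is coded by a word $w$ in
the alphabet of the Rauzy-Veech-Zorich induction, unique up to a cyclic shift.
Let $A(w)$ be the renormalization matrix, $\|A\|=\max_j\sum_i|A_{ij}|$, and let
$Per(\R,T)$ be the set of orbits that have a coding word with $\|A(w)\|\leq e^T$.
Bufetov \cite{bufetov} proved that $T^{-1}\log\#Per(\R,T)\to m$.

\begin{corollary}
\label{zip}
Theorem \ref{main} holds on $\Omega_0(\R)$, with $h=m$ and $\rho$ equal to the
genus. Moreover,
$$
\#Per(\R,T)\sim\frac{e^{mT}}{mT}.
$$
\end{corollary}

The asymptotics $\Pi(T)\sim e^{hT}/hT$, without a remainder, is due to Eskin and
Mirzakhani \cite{emcount} for moduli space and to Eskin, Mirzakhani and Rafi
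\cite{emr} for strata; see also Hamenst{\"a}dt \cite{ham}. Wright \cite{wright}
conjectured that it holds for all orbit closures, and Rached \cite{rached}
estimated the number of orbits in the thin part in rank one. Theorem \ref{main}
proves this conjecture. Avila and Gou{\"e}zel \cite{ag} raised the problem of
continuing $\zeta$ meromorphically and of deriving a count with correction terms.
Morita \cite{morita} studied periodic orbits of accelerated Rauzy inductions.

The proof has three steps. First we construct a Markov section whose
boundaries consist of surfaces with vertical or horizontal saddle connections. Its
return time has tail $e^{-(1-\delta)t}$, by the recurrence estimate of Eskin and
Masur \cite{eskinmasur} and Athreya \cite{athreya}. Markov models with exponential
tails were built earlier in \cite{agy,ad}; here the section must also code every
periodic orbit that meets it exactly once. The branches of the return map are
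projective, so Ruelle's method \cite{ruelle} expresses the zeta function of these
orbits through determinants. We bound the determinants by working on complex
neighbourhoods of width $1/|s|$, as in \cite{glz}.

Next, a zero of a determinant gives a pole of the Laplace transform of a
correlation function in a non-unitary representation of $SL(2,\RR)$. Such poles are
excluded at high frequency by a square-root cancellation along horocycles. The
argument is in the spirit of Liverani \cite{liverani} and Tsujii \cite{tsujii},
and it replaces the estimates of Ratner \cite{ratner} for unitary representations.

Finally, the orbits ``at infinity'', those missing the section, are counted by
a volume argument. Its cancellation of local multiplicities is modelled on
\cite{emcount}. It needs a polylogarithmic covering of the thick part of $\M$,
which we deduce from Filip's algebraicity theorem \cite{filip}, used in the manner
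of Dozier \cite{dozier}.

Two questions are left open. We do not identify the $s_j$ with small eigenvalues of
the foliated Laplacian, a relation anticipated in \cite{ag}. Nor do we claim that
the saving $1/2\rho$ is optimal; the optimal saving is unknown even for the modular
surface.

\section{Affine invariant manifolds and symbolic dynamics.}

\subsection{Definitions.}

Let ${\cal T}$ be the Teichm{\"u}ller space of translation structures on a closed
surface $S$ with prescribed cone angles at a finite nonempty set $\Sigma$. The
angle $2\pi$ is allowed. The periods of a structure are written $x+iy$ with
$x,y\in H^1(S,\Sigma;\RR)$, and its area is the intersection number
$\langle x,y\rangle$. The group $\Mod^\pm=\Mod(S,\Sigma)\times\{\pm1\}$ acts on
${\cal T}$, with $-1$ acting as the rotation by $\pi$.

Consider a connected manifold $X$, a group $\Gamma$ acting on it properly
discontinuously, a homomorphism $\Gamma\to\Mod^\pm$ that is injective on
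stabilizers, and an equivariant map $X\to{\cal T}$ that induces a proper map of the
quotients. Suppose that the periods define a local diffeomorphism from $X$ to
$V_\CC=V\oplus iV$, where $V\subset H^1(S,\Sigma;\RR)$ is a subspace whose Lebesgue
measure is preserved by $\Gamma$. The flows
$$
g_t(x,y)=(e^tx,e^{-t}y),\quad u_r^+(x,y)=(x+ry,y),\quad u^-_r(x,y)=(x,y+rx)
$$
generate an action of the universal cover of $SL(2,\RR)$ on $X$. It preserves the
Lebesgue measure $\vol$, the locus $X_1$ of area one, and the measure $\mu$ induced
on $X_1$. We call $\M=\Gamma\backslash X_1$ an {\it affine invariant manifold} if
$\mu(\M)$ is finite and $g_t$ is mixing on $\M$. We normalize so that $\mu(\M)=1$.
Put $h=\dim V$. Let $V_0$ be the kernel of the intersection form on $V$, and put
$2\rho=\dim V/V_0$. Subsets of $\M$ are identified with their preimages in $X_1$.

Components of strata of abelian or quadratic differentials are examples, the latter
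by means of the orienting double cover. So are components of strata of surfaces
with a marked horizontal separatrix \cite{masur,veech,veechteich}. By
\cite{emmeasure,emm}, an orbit closure is the image of an affine invariant manifold
under a map that is injective outside finitely many orbit closures of smaller
dimension. By induction on $h$, these carry $O(e^{(h-1)T})$ orbits of period at most
$T$, so Theorem \ref{main} passes to the image.

If $g_\ell q=\phi q$ with $q=(x,y)$, $\ell>0$ and $\phi\in\Gamma$, then $\phi$ is
pseudo-Anosov, $\phi x=e^\ell x$ and $\phi y=e^{-\ell}y$. These two eigenvalues of
$\phi$ on $H^1(S,\Sigma)$ are simple, and the moduli of all the others lie strictly
between them \cite{mcmullen}.

\subsection{The Avila-Gou{\"e}zel-Yoccoz metric.}

For $q\in X$ and $v\in V_\CC$, put $\|v\|_q=\sup_c|v(c)|/|c|$, where $c$ runs over
the saddle connections of $q$ and $|c|$ is the length. Let $d$ be the resulting
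path metric on $X$, and $B(p,r)$ its balls. The three flows above have speed at most
$1$, and
\begin{equation}
\label{growth}
\|v\|_{gq}\leq\|g\|\,\|v\|_q\qquad\mbox{for } g\in SL(2,\RR).
\end{equation}
Along a path of length $l$, the norm, the systole $\sys$ and the length of any
surviving saddle connection change by a factor at most $e^l$; see
\cite[\S2.2]{agy} and \cite[\S5]{ag}. The logarithm of the area is also Lipschitz.
Indeed, a real class $v$ is represented by a closed form bounded by $\|v\|_q$: extend
its primitive from the singular points of the universal cover to an equivariant
Lipschitz function.

By properness, short straight segments in $V_\CC$ therefore lift to $X$. So there
is $r_0>0$ such that, for every $p\in X$ and $r\leq r_0$, the period map is injective
on $B(p,r)$, and its image lies between the $\|\cdot\|_p$-balls of radii $r/2$ and
$2r$ about $p$.

\subsection{Recurrence.}

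Fix $0<\delta<1/10$ for the rest of the paper, and put $\beta=\delta/5$. The function
$H=\max(1,\sys^{-1-\beta})$ is proper on $\M$, and $\log H$ is Lipschitz. We use the
estimate of \cite{eskinmasur,athreya} in the form given in \cite[\S6]{ag}: for all
$t\geq0$ and $q\in\M$,
\begin{equation}
\label{drift}
\int_0^1H(g_tu_r^+q)\,dr\leq Ce^{-(1-2\beta)t}H(q)+C.
\end{equation}
Write $\bar q$ for the rescaling of $q\in X$ to area one.

\begin{lemma}
\label{recurrence}
There is a compact set $\Lambda\subset\M$, whose points diverge neither in the future
nor in the past, with the following property. For every neighbourhood $O$ of
$\Lambda$ and every $r\leq r_0/2$ there is $C$ such that, for all $p\in X_1$ and
$T\geq0$,
$$
\int_{\{q\in B(p,r):\ g_{[0,T]}\bar q\cap O=\emptyset\}}H(g_T\bar q)\,d\vol
\leq Ce^{-(1-\delta)T}H(p)\vol B(p,r).
$$
\end{lemma}

Proof. Take a large $\tau$ such that $e^{2\tau}$ is an integer. For $q\in\M$ and $a$
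uniformly distributed in $[0,1)$, put $a_j=e^{-2j\tau}\lfloor e^{2j\tau}a\rfloor$ and
$q_j=g_{j\tau}u^+_{a_j}q$. Then $g_{j\tau}u^+_aq=u^+_{a'}q_j$, where $a'$ is uniform
in $[0,1)$ given $a_j$. By (\ref{drift}), the conditional mean of $H(q_{j+1})$ is at
most $e^{-(1-3\beta)\tau}H(q_j)$ if $H(q_j)>e^\tau$, and at most
$e^{3\beta\tau}H(q_j)$ in any case. Hence there is a compact set $K$ such that
\begin{equation}
\label{visits}
\int_0^1H(g_{n\tau}u_a^+q)\,e^{-\tau J(a)}\,da\leq Ce^{-(1-3\beta)n\tau}H(q),
\end{equation}
where $J(a)$ is the number of $j\in[0,n)$ with $g_{j\tau}u_a^+q\in K$.

Let $\Lambda_M$ be the set of $q$ such that
$\#\{0\leq j<i:g_{\pm j\tau}q\in K\}\geq\beta i$ for both signs and all
$1\leq i\leq M$. These compact sets decrease; let $\Lambda$ be their intersection.
Then $\Lambda_M\subset O$ for some $M$.

Suppose that the orbit of $u_a^+q$ misses $O$ up to time $n\tau$. Every
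$j\in[M,n-M]$ is then an endpoint of an interval of indices in $[0,n]$ on which the
frequency of visits to $K$ is less than $\beta$. Choosing a subcover of multiplicity
at most two, we get $J(a)\leq2\beta n+2M+2$. By (\ref{visits}), the integral of
$H(g_Tu_a^+q)$ over such $a$ is at most $Ce^{-(1-\delta)T}H(q)$. It remains to
integrate over $q\in B(p,2r)$, using that $u_a^+$ preserves $\vol$ and that
$u^+_aB(p,2r)\supset B(p,r)$ for $0\leq a\leq r$. The Lemma is proved.

\subsection{A Markov section.}

A {\it rectangle} is a subset of a period chart of the form
$$
R=\{(x,y):x\in U_R,\ y\in W_R,\ \xi_R(x)=1,\ \langle x,y\rangle=1\}.
$$
Here $\xi_R=\langle\cdot,y_R\rangle$ for some $y_R\in V$, and $U_R,W_R\subset V$ are
connected open cones whose boundaries lie in finitely many hyperplanes. A rectangle
comes with convex open cones $\hat U_R$, $\hat W_R$ which contain the closures of
$U_R$, $W_R$ (less the origin) and define a larger relatively compact set $\hat R$ by
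the same formula. The rays of $x$ and $y$ are constant along an orbit, and the time
of travel from $R$ to $R'$ is $\log(\xi_R(x)/\xi_{R'}(x))$.

\begin{proposition}
\label{markov}
There are $\tau_0,n_0>0$ and a $\Gamma$-equivariant family of disjoint rectangles,
finite modulo $\Gamma$, whose union $\Y$ has the following properties.
\begin{enumerate}
\item The set $O=g_{(-1,1)}\Y$ is a neighbourhood of $\Lambda$. Visits of an orbit to
$\Y$ are at least $\tau_0$ apart.
\item Write $R\to_nR'$ if some orbit leaving $R$ makes its $n$-th return to $\Y$ in
$R'$. In this case $U_{R'}\subset U_R$ and $W_R\subset W_{R'}$. The points of $R$ that
travel to $R'$ are exactly those with $x\in U_{R'}$, and they all meet the same
rectangles on the way. The function $\log(\xi_R/\xi_{R'})$ varies by at most $1$ on
$\hat U_{R'}$.
\item If moreover $n\geq n_0$, then $\hat U_{R'}\subset U_R$ and
$\hat W_R\subset W_{R'}$.
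\end{enumerate}
\end{proposition}

Proof. {\it Transversals.} Through any $(x_0,y_0)\in X_1$ passes a compact piece of
the hypersurface $\langle x,y_0\rangle=1$ that is invariant under the stabilizer of
the point and has a short flow box disjoint from its other translates. Cover
$\Lambda$ by the interiors of finitely many such boxes, and treat the pieces in turn.
Each point of the current piece has a neighbourhood, invariant under the stabilizer,
that can be pushed along the flow, inside the box, off everything chosen earlier.
Cover the piece by finitely many such neighbourhoods and push them by distinct
times. Together with their translates, they form a disjoint union $Y$ of compact
pieces of hypersurfaces, which is compact modulo $\Gamma$. The orbit of any point of
$\Lambda$ meets the relative interior of $Y$ at a time $|t|<1/2$. Returns to $Y$ take
time at least some $c\in(0,1/2)$. Put $\tau_0=c/4h$.

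The space $\Gamma\backslash Y$ has dimension at most $2h-2$. Hence, for any $\eta>0$,
the interior of $Y$ has a cover by open sets of diameter less than $\eta$, finite
modulo $\Gamma$, which splits into $2h-1$ invariant families, each consisting of sets
with disjoint closures \cite{ostrand}. Push the $i$-th family by the time $i\tau_0$.
We obtain transversals $\Delta$ such that visits of an orbit to their closures are at
least $\tau_0$ apart. Choose, equivariantly, convex cones $\hat U_\Delta$,
$\hat W_\Delta$ that define a set $\hat R_\Delta\supset\overline\Delta$ of diameter
$O(\eta)$ in the same hypersurface. We fix $\eta$ much smaller than $\tau_0$.

{\it Walls.} Given $L$, let $Z^v_\Delta$ be the set of $x\in\hat U_\Delta$ such that
some point of the closure of $\hat R_\Delta$ whose real part lies on the ray of $x$ has
a vertical saddle connection of length at most $L$. Define
$Z^h_\Delta\subset\hat W_\Delta$ in the same way, using horizontal saddle connections.
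These sets are relatively closed and lie in finitely many hyperplanes.

A vertical saddle connection survives when $y$ varies and the ray of $x$ is fixed.
Within $\hat R_\Delta$ its length changes by a factor $e^{O(\eta)}<e^{\tau_0}$, while
$g_t$ multiplies it by $e^{-t}$. The horizontal case is symmetric. Therefore, if an
orbit with coordinates $(x,y)$ meets $\overline\Delta$ and later $\overline{\Delta'}$,
then
\begin{equation}
\label{walls}
x\in Z^v_\Delta\Rightarrow x\in Z^v_{\Delta'},\qquad
y\in Z^h_{\Delta'}\Rightarrow y\in Z^h_\Delta.
\end{equation}
Our rectangles are those $R$ for which $U_R$ is a component of
$\hat U_\Delta\setminus Z^v_\Delta$, $W_R$ is a component of
$\hat W_\Delta\setminus Z^h_\Delta$, and $\overline R\subset\Delta$. We put
$\hat R=\hat R_\Delta$.

{\it Property 1.} Let $z=(x,y)\in\Delta$ lie on the orbit of a point of $\Lambda$. Then
$z$ has no vertical or horizontal saddle connections, and both of its foliations are
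uniquely ergodic by Masur's criterion \cite{masurcrit}. Represent $z$ by zippered
rectangles, whose widths are linear coordinates for $x$. The cone of widths that share
the first $n$ steps of Rauzy induction with $x$ shrinks to the ray of $x$ as
$n\to\infty$ \cite{veech,yoccoz}. On the boundary of this cone the induction stops
within $n$ steps, which produces a vertical saddle connection of length bounded in terms
of $n$. Hence the component of $x$ in $\hat U_\Delta\setminus Z^v_\Delta$ shrinks to a
ray as $L\to\infty$. The same holds for $y$, after a rotation by $\pi/2$. So $z$ lies in
a rectangle for all large $L$. The sets $O\cap\Lambda$ are relatively open and increase
with $L$, so by compactness one value of $L$ serves for all of $\Lambda$.

{\it Property 2.} Consider the pairs $(x,y)\in U_{R'}\times W_R$ that are coordinates of
an orbit passing through $R$ and later through $R'$. They form a nonempty open set. This
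set is also closed: a limit orbit meets $\overline R$ and $\overline{R'}$, and
(\ref{walls}) excludes both $x\in\partial U_R$ and $y\in\partial W_{R'}$. By
connectedness, it is all of $U_{R'}\times W_R$. Again by (\ref{walls}), none of these
orbits meets the boundary of a rectangle between $R$ and $R'$, so they all meet the same
rectangles. Finally, if $z\in R$ and $g_tz\in R'$, then
$|\xi_R(v)|\leq Ce^t\|v\|_{g_tz}$ by (\ref{growth}), with $C$ independent of $\eta$.
Thus $\log(\xi_R/\xi_{R'})=t+O(\eta)$ on $\hat U_{R'}$.

{\it Property 3.} Repeat this argument on $\hat U_{R'}\times\hat W_R$, for orbits that
pass through $\hat R$ and $\hat R'$ and have $x\in U_R$, $y\in W_{R'}$. A limit orbit with
$x\in\partial U_R$ or $y\in\partial W_{R'}$ would have a saddle connection of length
$O(Le^{-n\tau_0})$ at a point of the closure of $\hat R'$ or of $\hat R$. This is
impossible for large $n$. The Proposition is proved.

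\subsection{Return times and periodic points.}

Choose equivariant Euclidean norms $|\cdot|_R$ on $V$. Let
$D_R=U_R\cap\{\xi_R=1\}$. For $R\to_nR'$, let $t=t(R,R')\geq n\tau_0$ be the infimum of
the travel time, and let $P(x)=x/\xi_R(x)$, a map from $D_{R'}$ to $D_R$. Then there is
$\theta<1$ such that
\begin{equation}
\label{contraction}
|v|_R\leq Ce^t|v|_{R'},\qquad |DP|\leq C\theta^n\ \mbox{ on }D_{R'}.
\end{equation}
The first bound is (\ref{growth}). The second holds because, by Property 3, each block
of at least $n_0$ steps contracts the Hilbert metrics of the cones $\hat U$ by a definite
factor. The cones $W$ are contracted in the same way in the opposite direction.

The sets $P(D_{R'})\subset D_R$, for fixed $R$ and $n$, are disjoint and have measure
comparable to $e^{-ht}$. For $n=1$, the corresponding orbits miss $O$ between the times $1$
and $t-1$. By Lemma \ref{recurrence}, the sum of $e^{-ht}$ over the one-step transitions
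from $R$ with $t\geq T$ is $O(e^{-(1-\delta)T})$. Consequently,
\begin{equation}
\label{sums}
\sum_{R\to_nR'}e^{-ht}\leq C,\qquad
\sum_{R\to_nR'}e^{-\sigma t}\leq C_\sigma^n\quad\mbox{for }\sigma>h-1+\delta.
\end{equation}
Since stabilizers are finite, these bounds hold whether we fix $R$ or $R'$.

Let $\F$ be the return map to $\Y$, and suppose that $R\to_n\phi R$ with $\phi\in\Gamma$.
By Properties 2 and 3 and contraction, $\phi$ fixes a unique ray in $U_R$ and a unique ray
in $W_R$. These rays define a point $z\in R$, and $\F^nz=\phi z$ by Property 2. Conversely,
any such equality implies $R\to_n\phi R$. Thus the pairs $(R,\phi)$ with $R\to_n\phi R$
correspond bijectively to the pairs $(z,\phi)$ with $\F^nz=\phi z$.

\section{Counting periodic orbits.}

Let $\zeta_\Y$ be the product defining $\zeta$, restricted to the orbits that meet $\Y$.

\begin{lemma}
\label{compact}
The first statement of Theorem \ref{main} holds for $\zeta_\Y$, with $h-1$ replaced by
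$h-1+\delta$.
\end{lemma}

\begin{lemma}
\label{infinity}
For any neighbourhood $O$ of $\Lambda$, the number of periodic orbits of period at most $T$
that miss $O$ is $O(T^Ce^{(h-1+\delta)T})$.
\end{lemma}

Both Lemmas are proved in the next section. We first deduce the results of the Introduction.

Proof of Theorem \ref{main}. By Lemma \ref{infinity}, $\log(\zeta/\zeta_\Y)$ is a Dirichlet
series that converges absolutely for $\re s>h-1+\delta$. Since $\delta$ is arbitrary, Lemma
\ref{compact} gives the first statement.

Put $\psi(T)=\sum_{n\ell(\gamma)\leq T}\ell(\gamma)$. Let $\varphi\geq0$ be smooth, supported
in $[-1,1]$ and of integral one, and let $\hat\varphi(s)=\int e^{sa}\varphi(a)\,da$. For
$0<\eta<1$,
$$
\psi_\eta(T):=\int\psi(T+\eta a)\varphi(a)\,da
=-\frac1{2\pi i}\int_{\re s=h+1}\frac{\zeta'(s)}{\zeta(s)}\,\hat\varphi(\eta s)\,e^{sT}\,\frac{ds}s.
$$
Move the contour to a line $\re s=\sigma\in(h-1,h-1+\epsilon)$ free of zeros and poles. We get
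$$
\psi_\eta(T)=\sum_j\nu_j\hat\varphi(\eta s_j)\frac{e^{s_jT}}{s_j}
+O\bigl(e^{(h-1+\epsilon)T}\eta^{1-2\rho-\epsilon}\bigr),
$$
where the sum is now over all zeros and poles to the right of this line, including $s=h$. Since
$\psi_\eta(T-\eta)\leq\psi(T)\leq\psi_\eta(T+\eta)$, we may replace $\psi_\eta$ by $\psi$ and
$\hat\varphi$ by $1$ at the cost of $O(\eta e^{hT})$. Take $\eta=e^{-T/2\rho}$. The terms of
$\psi$ with $n\geq2$ contribute $O(Te^{hT/2})$, and $h/2\leq h-1$. Summation by parts gives the
second statement.

\medskip

Proof of Corollary \ref{zip}. The periodic orbits in $\Omega_0(\R)$ correspond bijectively, with
the same periods, to those in the component of surfaces with a marked horizontal separatrix that
is determined by $\R$ \cite{veech,boissy}. This gives the first claim.

Next we show that only $O(e^{(h-c)T})$ orbits of period at most $T$ miss a given nonempty open
set, for some $c>0$. By ergodicity and contraction, there is a finite sequence of successive
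rectangles such that every orbit following a translate of it meets the open set. By ergodicity
again, such a translate can be reached from every rectangle. Distortion is bounded by Property 2,
so the sum of $e^{-ht}$ over the $n$-step transitions from $R$ that contain no such translate
decays exponentially in $n$. By H{\"o}lder's inequality and (\ref{sums}), the sum of
$e^{-\sigma t}$ over all such transitions, for all $n$, converges for some $\sigma<h$. Together
with Lemma \ref{infinity}, this proves the assertion.

Let $w$ code $\gamma$. Let $\la$ be the positive eigenvector of $A(w)$ with $\sum\la_j=1$, and let
$v$ be the vector of column sums of $A(w)$. Then
$$
e^{\ell(\gamma)}=\sum_jv_j\la_j\leq\max_jv_j=\|A(w)\|,
$$
so $\#Per(\R,T)\leq\Pi(T)$.

For the lower bound, fix $\eta>0$. Take a word ${\bf q}$ such that every vector in
$A({\bf q})^t\RR^m_+$ is proportional to the vector $v^0$ of column sums of $A({\bf q})$, up to
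factors $e^{\pm\eta}$ in each coordinate. A high power of a closed word with positive matrix will
do. Let $v^0_j$ be the largest coordinate. A Rauzy step adds the column of the winner to that of
the loser, so $j$ is not the last winner of ${\bf q}$. The only condition on the lengths that follow
${\bf q}$ is that this last winner lose at the next step. Hence there is a word ${\bf p}$ such that
${\bf qp}$ is allowed and $\la_j\geq e^{-\eta}$ whenever the code of $\la$ begins with ${\bf p}$.

If $w$ begins with ${\bf p}$ and ends with ${\bf q}$, then
$e^{\ell(\gamma)}\geq v_j\la_j\geq e^{-3\eta}\|A(w)\|$. The cylinder of ${\bf qp}$ has a flow box
with nonempty interior, and all but finitely many periodic orbits through it have such a coding word.
Therefore $\#Per(\R,T)\geq\Pi(T-3\eta)-O(e^{(m-c)T})$. Letting $T\to\infty$ and then $\eta\to0$
completes the proof.

\section{Proof of Lemmas \ref{compact} and \ref{infinity}.}

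\subsection{``The compact part'': determinants.}

Here $s=\sigma+ib$, with $\sigma$ in a compact subset of $(h-1+\delta,\infty)$, and $0\leq k<h$. For
a small $\eta>0$, put
$$
{\cal B}_R=\{v+v_0:\ v\in\CC\otimes\ker\xi_R,\ |v|_R<\eta,\ \ v_0\in\CC\otimes V_0,\ |v_0|_R<1\},
$$
and $\Omega_R=D_R+{\cal B}_R$. The functionals $\xi_R$ vanish on $V_0$. For $R\to_nR'$ we have
$$
P(x+v)=P(x)+\frac{\xi_R(x)}{\xi_R(x+v)}\,DP(x)v,\qquad DP(x)V_0=V_0,
$$
and $\xi_R(x+v)=\xi_R(x)(1+O(\eta))$ for $x\in D_{R'}$, $v\in{\cal B}_{R'}$. By (\ref{contraction}),
there is $N$, independent of $\eta$, such that
$P(\Omega_{R'})\subset D_R+\frac12{\cal B}_R$ whenever $n\geq N$.

Let $\A_k$ be the Hilbert space of equivariant families $f=(f_R)$ of square integrable holomorphic maps
$f_R:\Omega_R\to\bigwedge^kV_\CC^*$. For $n\geq N$, define
$$
(L_s^{(n)}f)_{R'}(x)=\sum_{R\to_nR'}\xi_R(x)^{-s-k}f_R\bigl(x/\xi_R(x)\bigr).
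$$
If the $f_R$ are regarded as homogeneous functions of degree $-s-k$, this is simply their sum. Hence
$L_s^{(n)}L_s^{(n')}=L_s^{(n+n')}$. By (\ref{contraction}), the norm of each term is at most
$Ce^{C\eta|b|}e^{-\sigma t}$ times the supremum of $|f_R|_R$ on $D_R+\frac12{\cal B}_R$. By
(\ref{sums}), the $L_s^{(n)}$ are operators of trace class, holomorphic in $s$.

Choose one rectangle in each $\Gamma$-orbit, and let $\Gamma_R$ be its stabilizer. The trace formula for
weighted composition operators \cite{ruelle} gives
\begin{equation}
\label{trace}
\tr L_s^{(n)}=\sum_R\frac1{\#\Gamma_R}\sum_{\phi:\,R\to_n\phi R}
\frac{e^{-(s+k)\ell}\tr\bigwedge^k\phi}{\prod_{i=2}^h(1-\alpha_ie^{-\ell})},
\end{equation}
where $e^\ell,\alpha_2,\dots,\alpha_h$ are the eigenvalues of $\phi$ on $V$. Differentiating the
characteristic polynomial of $e^{-\ell}\phi$ at $1$, we find
$$
\prod_{i=2}^h(1-\alpha_ie^{-\ell})=\sum_{k=0}^{h-1}(-1)^k(h-k)\,e^{-k\ell}\tr{\textstyle\bigwedge^k}\phi.
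$$
Each fixed point of $\F^n$ in $\Gamma\backslash\Y$ accounts for exactly $\#\Gamma_R$ elements $\phi$ in
(\ref{trace}). Therefore, for $\sigma>h$,
\begin{equation}
\label{product}
\zeta_\Y(s)=e^{Q(s)}\prod_{k=0}^{h-1}d_k(s)^{(-1)^{k+1}(h-k)},\qquad
d_k(s)=\exp\Bigl(-\sum_{n\geq N}\frac{\tr L_s^{(n)}}n\Bigr).
\end{equation}
The series converge by the first bound in (\ref{sums}). The function $Q$ collects the terms with $n<N$,
and is a Dirichlet series that converges absolutely for $\sigma>h-1+\delta$. By (\ref{trace}), $d_k$ does
not depend on $\eta$.

\begin{proposition}
\label{order}
The function $d_k$ is holomorphic for $\sigma>h-1+\delta$, and
$\log|d_k(s)|\leq C_\epsilon(1+|b|)^{2\rho-1+\epsilon}$ for every $\epsilon>0$.
\end{proposition}

Proof. The operators $L^{(n)}_s$ commute, and $(L_s^{(n)})^N=(L_s^{(N)})^n$. Hence their nonzero spectrum
is carried by the generalized eigenspaces of $L^{(N)}_s$ with nonzero eigenvalues. On these spaces
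$L_s^{(n)}$ is the $n$-th power of $L_s^{(N+1)}(L_s^{(N)})^{-1}$. If $z_j$ are the eigenvalues of the
latter operator, then $\tr L_s^{(n)}=\sum_jz_j^n$ by Lidskii's theorem. So
$$
\exp\Bigl(-\sum_{n\geq N}\frac{w^n}n\tr L_s^{(n)}\Bigr)=\prod_jE(wz_j),\qquad
E(z)=(1-z)\exp\sum_{n<N}\frac{z^n}n.
$$
This is an entire function of $w$, bounded by $\exp(C|w|^N\sum|z_j|^N)$. Its Taylor coefficients are
holomorphic in $s$, and the bound is locally uniform in $s$. Its value at $w=1$ is thus the holomorphic
continuation of $d_k$.

Now take $\eta=\eta_0/(1+|b|)$ with $\eta_0$ small. Then $L_s^{(N)}$ is uniformly bounded in the supremum
norm, so $|z_j|\leq C$. Cover $D_R+\frac12{\cal B}_R$ by $O(\eta^{1-2\rho})$ translates of
$\frac18{\cal B}_R$ centred in this set. On each of them, replace $f_R$ by its Taylor polynomial of degree
less than $p$. By Cauchy's estimates, this approximates $L_s^{(N)}$, as an operator into $L^2$, within
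$C\eta^{-C}2^{-p}$ by an operator of rank $O(\eta^{1-2\rho}p^{h-1})$. If $\sigma_j$ are the singular values
of $L_s^{(N)}$, Weyl's inequality gives
$$
\sum_j|z_j|^N\leq C\sum_j\log(1+|z_j|^N)\leq C\sum_j\log(1+\sigma_j)\leq C\eta^{1-2\rho}|\log\eta|^h.
$$
The Proposition is proved.

\subsection{``The compact part'': zeros of the determinants.}

Fix $\eta$ again. By the analytic Fredholm theorem, the operator
$$
G_s=\sum_{n\geq N}L_s^{(n)}=(1-L_s^{(N)})^{-1}\sum_{n=N}^{2N-1}L_s^{(n)}
$$
is meromorphic for $\sigma>h-1+\delta$. Let $n\geq2N$. Differentiating (\ref{trace}) in $s$ multiplies each
term by $-\ell$. In $\tr(\partial_sL_s^{(N)}L_s^{(n-N)})$ the factor is instead minus the time spent on $N$
consecutive steps of the periodic orbit. The average of this time over cyclic shifts is $N\ell/n$. Thus, up
to a holomorphic function,
\begin{equation}
\label{logder}
\frac{d_k'(s)}{d_k(s)}=-\frac1N\tr\bigl(\partial_sL_s^{(N)}\,G_s\bigr).
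\end{equation}
In particular, every zero of $d_k$ is a pole of $G_s$.

We now express $G_s$ through correlations. Let ${\mathfrak H}$ be the space of equivariant maps
$F:X_1\to\bigwedge^kV_\CC^*$ that are square integrable over $\M$. The fibre over $q$ is given a Hermitian
norm uniformly comparable to the norm induced by $\|\cdot\|_q$. By (\ref{growth}), the representation
$\pi(g)F=F\circ g^{-1}$ satisfies $\|\pi(g)\|\leq C\|g\|^k$.

Write $\mu=dx\,d\mu_x(y)$, where $\mu_x$ is the measure that $dy$ induces on the hyperplane
$\langle x,y\rangle=1$. The function $f_R^0(x)=\mu_x(W_R)$ is smooth, positive, and homogeneous of degree
$-h$. Let $\chi\geq0$ be smooth and supported in $I_0=(-\tau_0/2,\tau_0/2)$. Given $f\in\A_k$, put
$$
F(x,y)=\chi(\log\xi_R(x))\,\frac{f_R(x/\xi_R(x))}{f^0_R(x)}
$$
on each flow box $g_{I_0}R$, and $F=0$ elsewhere. Fix $R'$ and a smooth $\bigwedge^kV_\CC$-valued function
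$a(x)$ with compact support in $U_{R'}\cap\{\log\xi_{R'}\in I_0\}$. Define a functional on ${\mathfrak H}$ by
$\Psi(F')=\int_{g_{I_0}R'}F'\cdot a\,d\mu$.

By Property 2, the points of $g_{I_0}R'$ that come from $R$ are those with $y\in W_R$. Integrating in $y$, we
see that $R$ contributes
$$
e^{-ht}\int\chi(\log\xi_R(x)-t)\,f_R(x/\xi_R(x))\cdot a(x)\,dx
$$
to $\Psi(\pi(g_t)F)$. Therefore, for $\sigma>h$,
\begin{equation}
\label{link}
\int_0^\infty e^{(h-s-k)t}\,\Psi(\pi(g_t)F)\,dt=\hat\chi(s+k)\int(G_sf)_{R'}\cdot a\,dx+Q_1(s).
\end{equation}
Here $\hat\chi(s)=\int e^{st}\chi(t)\,dt$, and $G_sf$ is extended homogeneously. The function $Q_1$ accounts for
fewer than $N$ returns and is holomorphic for $\sigma>h-1+\delta$. If $G_s$ has a pole at $s_0$, then the right
side has a pole of the same order for a suitable choice of $f$, $R'$, $a$ and $\chi$. Indeed, a nonzero
holomorphic function cannot vanish on $D_{R'}$, and $\hat\chi(s_0+k)\neq0$ if $\chi$ has small support.

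Both $F$ and the density of $\Psi$ are bounded, compactly supported in $\M$, and smooth up to jumps along
finitely many hypersurfaces. Hence $\|\pi(u^+_r)F-F\|$ and $\|\Psi\circ\pi(u_r^-)-\Psi\|$ are $O(|r|^{1/2})$. By
Lemma \ref{high} of Appendix B, the left side of (\ref{link}) is holomorphic for $\sigma>h-1+\delta$, $|b|>b_0$,
where $b_0$ does not depend on $F$ and $\Psi$. So $d_k$ has no zeros in this region, and has only finitely many in
$\sigma\geq h-1+\delta+\epsilon$.

The function $\log d_k$ is bounded for $\sigma\geq h+1$. Apply the Borel-Carath{\'e}odory inequality and
Proposition \ref{order} in discs centred at $h+1+ib$. This gives $d_k'/d_k=O(|b|^{2\rho-1+\epsilon})$ for
$\sigma\geq h-1+\delta+\epsilon$ and large $|b|$. By (\ref{product}), the same bound holds for
$\zeta_\Y'/\zeta_\Y$.

It remains to examine the line $\sigma=h$. The denominators in (\ref{trace}) are $1+O(\theta^n)$. By
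(\ref{sums}), $\log(\zeta_\Y d_0)$ is therefore bounded for $\sigma>h$, and it suffices to find the zeros of $d_0$
on this line. For $k=0$, mixing gives
$$
\Psi(\pi(g_t)F)\to\hat\chi(h)\,{\cal I}(f)\int f^0_{R'}\,a\,dx,\qquad
{\cal I}(f)=\sum_R\frac1{\#\Gamma_R}\int_{D_R}f_R,
$$
where $D_R$ carries the measure induced by $dx$. By (\ref{link}), the only pole of $G_s$ on the line is at $s=h$.
It is simple, with residue $f\mapsto{\cal I}(f)f^0$. By (\ref{logder}), the order of $d_0$ at $h$ is
$N^{-1}{\cal I}(-\partial_sL_h^{(N)}f^0)$. This is $N^{-1}$ times the integral of the $N$-th return time over
$\Gamma\backslash\Y$, with respect to the measure induced by $\mu$. By ergodicity and Kac's formula, it equals
$\mu(\M)=1$. Lemma \ref{compact} is proved.

\subsection{Periodic orbits ``at infinity''.}

We begin by showing that $\sys\geq e^{-C\ell}/C$ along an orbit of period $\ell$. Let $c$ be a saddle connection
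on a surface $(x,y)$ of the orbit, let $\phi$ be the affine automorphism of this surface, and let
$n=\dim H_1(S,\Sigma)$. The graph $G=c\cup\phi c\cup\dots\cup\phi^{n-1}c$ has length at most $ne^{n\ell}|c|$. The
span of these $n$ classes is $\phi$-invariant, and neither $x$ nor $y$ vanishes on it. Since the extreme eigenvalues
of $\phi$ are simple, this span contains the Poincar{\'e} duals of $x$ and $y$. The abelian differential is therefore
exact on $S\setminus G$. By Stokes' formula, the area, which is $1$, is at most $(2ne^{n\ell}|c|)^2$.

Fix $r$ much smaller than $r_0$. We also take it so small that $\bar q$ lies outside a fixed smaller neighbourhood
$O'$ of $\Lambda$ whenever $q$ is within $4r$ of $X_1\setminus O$. By Lemma \ref{cover} of Appendix A, every orbit of
period at most $T+r$ passes through one of $O(T^C)$ balls $B(p,r)$ with $p\in X_1$. There are finitely many orbits of
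period less than $2$. So let $T\geq2$, and let ${\cal P}$ be the set of orbits with period in $[T,T+r]$ that miss $O$
and pass through $B(p,r)$. It is enough to show that $\#{\cal P}=O(e^{(h-1+\delta)T})$, uniformly in $p$.

For $\gamma\in{\cal P}$ of period $\ell$, choose a point $q_\gamma\in B(p,r)$ over $\gamma$ and
$\phi_\gamma\in\Gamma$ with $g_\ell q_\gamma=\phi_\gamma q_\gamma$. Put
$$
E_\gamma=\{q_\gamma+v+iw:\ v,w\in V,\ \|e^\ell v\|_{g_\ell q_\gamma}<r,\ \|w\|_{q_\gamma}<r\}.
$$
Since $\phi_\gamma$ preserves volume, $\vol E_\gamma\geq C^{-1}e^{-hT}\vol B(p,r)$. By (\ref{growth}),
$d(g_tz,g_tq_\gamma)\leq4r$ for $z\in E_\gamma$ and $0\leq t\leq\ell$. In particular,
$d(g_Tz,\phi_\gamma z)\leq9r$.

Let $I=\{\psi\in\Gamma:d(p,\psi p)\leq30r\}$, and consider the sets $\psi E_\gamma$ with
$(\psi,\gamma)\in I\times{\cal P}$. They lie in $B(p,35r)$. Their points $z$ satisfy
$g_{[0,T]}\bar z\cap O'=\emptyset$ and $H(g_T\bar z)\geq H(p)/C$. By Lemma \ref{recurrence}, their union has volume at
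most $Ce^{-(1-\delta)T}\vol B(p,r)$.

We claim that each point $z$ lies in at most $C\#I$ of these sets. Suppose that
$z\in\psi E_\gamma\cap\psi_0E_{\gamma_0}$, and put $\phi=\psi\phi_\gamma\psi^{-1}$ and
$\phi_0=\psi_0\phi_{\gamma_0}\psi_0^{-1}$. Then $d(\phi z,\phi_0z)\leq18r$ and $d(z,\psi_0p)\leq5r$, whence
$\psi_0^{-1}\phi_0^{-1}\phi\psi_0\in I$. So there are at most $\#I$ possible elements $\phi$. Given $\phi$, the periods
of $\psi q_\gamma$ are eigenvectors for its two extreme eigenvalues, which are simple. Since the period map is injective
on $B(p,r_0)$, this determines $\psi q_\gamma$ up to a flow time $O(r)$. Hence $\gamma$ is determined. As $\gamma$ has
least period at least $2$, the element $\psi$ is determined up to the stabilizer of $q_\gamma$, whose order is bounded.
This proves the claim.

Comparing volumes, we obtain
$$
\#I\cdot\#{\cal P}\cdot e^{-hT}\leq C\,\#I\cdot e^{-(1-\delta)T}.
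$$
The factor $\#I$ cancels, and Lemma \ref{infinity} follows.

\section{Appendix A: Covering the thick part.}

\begin{lemma}
\label{cover}
For every $r>0$ there is $C$ such that, for $0<\epsilon<1/2$, the subset $\{\sys\geq\epsilon\}$ of $\M$ is covered by at
most $C|\log\epsilon|^C$ balls of radius $r$.
\end{lemma}

Let ${\cal N}$ be the image of $X$ in the stratum. By Filip's theorem \cite{filip}, ${\cal N}$ is an algebraic subvariety.
(Marked regular points can be turned into zeros by a branched cover.) Take a smooth point of ${\cal N}$ and a Euclidean
Delaunay triangulation of the corresponding surface. Evaluation on the edges identifies $V$ with a subspace of
$\RR^{\rm edges}$. The combinatorial triangulation together with this subspace will be called a {\it type}.

\begin{proposition}
\label{types}
There are finitely many types.
\end{proposition}

Proof. Suppose that surfaces $(C_n,\omega_n)$ have pairwise distinct types. We pass to subsequences freely. Assume that the
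pointed curves $C_n$ converge to a stable curve, and take its Kuranishi family, with equations $zz'=t_i$ at the nodes.

Consider the part of a small closed polydisc in the base where each $t_i$ is nonzero and lies in a given quadrant. This part
is contractible, so the curves over it can be marked consistently. Over it, the smooth points of the projectivization of
${\cal N}$ form a relatively compact semianalytic subset of the projectivized Hodge bundle. Such a set has finitely many
components, and on each of them $V$ is constant. We may thus assume that $V$ is the same for all $n$. It remains to show that
the classes of the Delaunay edges in $H_1(S,\Sigma)$ stay in a finite set.

A Delaunay edge is homologous to the difference of two radii of an empty disc. Each radius $\alpha$ is a straight segment and
a shortest path between its endpoints. Cover $C_n$ by the necks $|t_i|/c<|z|<c$ and by thick pieces that overlap them in
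annuli of fixed modulus. By \cite[Theorem 10]{ekz}, suitable multiples of $\omega_n$ converge on each thick piece to a nonzero
differential. By Hurwitz's theorem, the limit vanishes only at marked points. The part of $\alpha$ between its first and last
visits to a thick piece is no longer than the diameter of that piece. So $\alpha$ splits into boundedly many arcs, each of
which either has bounded rescaled length in a thick piece or lies in a neck. Since $\arg t_i$ is bounded, it suffices to bound
the change of $\arg z$ along an arc in a neck.

There $\omega_n=f(z)\,dz/z$ with $f\neq0$, and $zf'/f$ is bounded on both boundary circles. By Laurent expansion,
$f=c_nz^ke^{u(z)}$, where the integer $k$ is bounded and $u=O(|z|+|t_i/z|)$. Decreasing $c$, we may assume that $u$ is small.
Put $w=\log z$.

If $k=0$, a primitive of $\omega_n$ is a constant multiple of $w+O(1)$. A slightly smaller neck then lies in a flat cylinder,
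around which a shortest path makes at most half a turn. If $k\neq0$, parametrize $\alpha$ by arc length in $w$. As $\alpha$ is
straight, $\arg\dot w=\psi-\im u$, where $\psi={\rm const}-k\im w$. Hence $\dot\psi=-k\sin(\psi-\im u)$. So $\psi$ can cross the
levels $\pi/2+2\pi{\mathbb Z}$ only in one direction, and the levels $-\pi/2+2\pi{\mathbb Z}$ only in the other. It therefore
varies by at most $2\pi$. The Proposition is proved.

\medskip

Proof of Lemma \ref{cover}. We use a theorem of Xia \cite[Theorem 1]{xia}. Consider a sequence of discs in the plane such that
consecutive circles cross and the two arcs cut on a circle by its neighbours do not overlap. Consider a segment that joins the
first circle to the last and crosses the common chords in order. Then its endpoints are joined by a path, made of common chords
and arcs between them, that is less than twice as long.

Apply this to the developed circumscribed discs of the Delaunay triangles crossed by a saddle connection $c$, omitting
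repetitions, and replace the arcs by the edges inscribed in them. We find that $c$ is homologous to a path of Delaunay edges of
length at most $2|c|$. Hence
\begin{equation}
\label{spanner}
\|v\|_q\leq2\max_e|v(e)|/|e|,
\end{equation}
where $e$ runs over the Delaunay edges of $q$.

If $q$ has area one and $\sys(q)\geq\epsilon$, then these edges have lengths in $[\epsilon,C/\epsilon]$. Cover this range of edge
vectors by $O(|\log\epsilon|)$ discs $|z-z_0|<\eta|z_0|$, where $\eta$ is small compared with $r$ and $r_0$. Fix a type, and fix a
disc for each edge. The edge vectors in $V_\CC$ that lie in these discs and give positively oriented triangles form a semialgebraic
set of bounded complexity. It has a bounded number of connected components.

Choose a base point in each component. Suppose that the Delaunay triangulation of $q\in X$ lies in a component. By
(\ref{spanner}), a path in this component from $q$ to the base point stays within $O(\eta)$ of $q$ in the norm $\|\cdot\|_q$. It
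therefore lifts to $B(q,r/4)$. By properness, a bounded number of points of $\Gamma\backslash X$ lie over a given surface with a
given tangent space. Together with Proposition \ref{types}, this gives the required cover for the points lying over the smooth
locus of ${\cal N}$. These points are dense, and the Lemma follows.

\section{Appendix B: Correlations at high frequency.}

\begin{lemma}
\label{high}
Let $\pi$ be a strongly continuous representation of the universal cover of $SL(2,\RR)$ on a Hilbert space. Suppose that
$T_t=e^{-kt}\pi(g_t)$ is bounded for $t\geq0$ and that $\|\pi(u_r^+)\|$ grows at most polynomially. For every $0<\delta<1$ there is
$b_0$ with the following property. If a vector $F$ and a bounded functional $\Psi$ satisfy
$$
\|\pi(u_r^+)F-F\|+\|\Psi\circ\pi(u^-_r)-\Psi\|=O(|r|^{1/2})\qquad\mbox{as } r\to0,
$$
then $\int_0^\infty e^{-zt}\Psi(T_tF)\,dt$ extends holomorphically to the region $\re z>-1+\delta$, $|\im z|>b_0$.
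\end{lemma}

Proof. Let ${\sf G},{\sf U}^\pm$ be the generators of $\pi(g_t)$ and $\pi(u^\pm_r)$, and write $\pi_r=\pi(u^-_r)$. Then
$$
{\sf U}^+T_t=e^{-2t}T_t{\sf U}^+,\qquad\pi_rT_t=T_t\pi_{e^{2t}r},\qquad
{\sf U}^+\pi_r=\pi_r({\sf U}^++r{\sf G}-r^2{\sf U}^-).
$$
Replace the squared norm by the equivalent one $\int e^{-|r|}\|\pi(u_r^+)v\|^2dr$. Then
\begin{equation}
\label{skew}
|({\sf U}^+v,w)+(v,{\sf U}^+w)|\leq\|v\|\,\|w\|.
\end{equation}
For $a>0$, put
$$
[v]_a=\sup_I\Bigl\|\frac1a\int_I\pi_rv\,dr\Bigr\|,
$$
the supremum being over intervals $I\subset[-a,a]$. If $\psi$ is supported in an interval of length $O(a)$ inside a fixed bounded
set, then $\|\int\psi(r)\pi_rv\,dr\|\leq Ca\,{\rm Var}(\psi)[v]_a$. Also, $[T_tv]_a\leq C[v]_{e^{2t}a}$, and $[v]_{a'}\leq C[v]_a$ for
$a\leq a'\leq1$.

{\it A contraction.} Let $-1+\delta<\re z<1$, and put $b=\im z$ and $a=|b|^{-1/2}$. Let $\tau\geq1$ and $J=e^{2\tau}$, and assume that
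$|b|>b_0:=J^2$, so that $Ja<1$. Fix $\varphi\in C_c^\infty(0,1)$ of integral one, and define
$$
\tilde v=\int e^{-zt}\varphi(t)T_tv\,dt,\qquad M_zv=e^{-z\tau}T_\tau\tilde v,\qquad
\|v\|_*=[v]_a+\|{\sf U}^+v\|.
$$
We claim that $\|M_zv\|_*\leq\frac12\|v\|_*$ if $\tau$ is large enough. By density we may take $v$ smooth. The constants in the proof
of the claim do not depend on $\tau$ or $z$.

Integration by parts in $t$ shows that $[\tilde v]_a+[{\sf G}\tilde v-ib\tilde v]_a\leq C[v]_a$. Take $\psi\in C_c^\infty(-1,1)$ whose
integer translates sum to $1$. For integers $|j|\leq J$, put
$$
w_j=\frac1a\int\psi(r/a-j)\,\pi_r\tilde v\,dr.
$$
Then $\|w_j\|\leq C[v]_a$, and
$$
a{\sf U}^+w_j=\int\psi(r/a-j)\,\pi_r({\sf U}^++r{\sf G}-r^2{\sf U}^-)\tilde v\,dr.
$$
The term with ${\sf U}^+$ is $O(\|{\sf U}^+v\|)$. In the term with ${\sf G}$, replace ${\sf G}$ by $ib$ and then $r$ by $ja$. Since
$|b|a^2=1$, this term is $\pm ijw_j+O([v]_a)$, the sign being that of $b$. The term with ${\sf U}^-$ is $O((Ja)^2[v]_a)$, after an
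integration by parts in $r$. Thus
$$
a{\sf U}^+w_j=\pm ijw_j+O(\|v\|_*).
$$
By (\ref{skew}), it follows that $|(w_j,w_{j'})|\leq C\|v\|_*^2/(1+|j-j'|)$. So any sum of distinct $w_j$ has norm at most
$C(J\log J)^{1/2}\|v\|_*$. For an interval $I\subset[-Ja,Ja]$, the vector $a^{-1}\int_I\pi_r\tilde v\,dr$ is such a sum, up to two end
terms of size $O([v]_a)$. Therefore
$$
[M_zv]_a\leq Ce^{-\tau\re z}[\tilde v]_{Ja}\leq C\tau^{1/2}e^{-\delta\tau}\|v\|_*.
$$
Also $\|{\sf U}^+M_zv\|\leq Ce^{-\tau}\|{\sf U}^+v\|$. This proves the claim, and we now fix $\tau$.

{\it Regular data.} For $\re z>0$, put ${\sf R}_z=\int_0^\infty e^{-zt}T_t\,dt$. Then ${\sf R}_z=\sum_{n\geq0}B_zM_z^n$, where
$$
B_z={\sf R}_z(1-M_z)=\int_0^{\tau+1}e^{-zt}\Bigl(1-\int_{-\infty}^{t-\tau}\varphi\Bigr)T_t\,dt
$$
is entire. We have $[B_zw]_1\leq C[w]_1\leq C[w]_a$. Suppose that a functional $\Psi'$ satisfies $|\Psi'(w)|\leq[w]_1$ for all $w$. By
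the claim, $\Psi'({\sf R}_zv)$ extends holomorphically to the region under consideration, and is bounded there by
$C(\|v\|+\|{\sf U}^+v\|)$.

{\it General data.} Let $P_j$ and $Q_j$ be the averages of $\pi(u_r^+)$ and $\pi(u_r^-)$ over $0\leq r\leq e^{-2j}$, and put
$P_{-1}=Q_{-1}=0$. Then $F=\sum_{j\geq0}F_j$ and $\Psi=\sum_{l\geq0}\Psi_l$, where
$$
F_j=(P_j-P_{j-1})F,\qquad\Psi_l=\Psi\circ(Q_l-Q_{l-1})(Q_l+Q_{l-1}).
$$
By the hypothesis, $\|F_j\|\leq Ce^{-j}$, $\|{\sf U}^+F_j\|\leq Ce^j$ and $|\Psi_l(w)|\leq Ce^{-l}[w]_{e^{-2l}}$. Consequently,
$$
\|T_jF_j\|+\|{\sf U}^+T_jF_j\|\leq Ce^{-j},\qquad|\Psi_l(T_lw)|\leq Ce^{-l}[w]_1.
$$
For $\re z>0$,
$$
\Psi_l({\sf R}_zF_j)=\int_0^{j+l}e^{-zt}\Psi_l(T_tF_j)\,dt+e^{-z(j+l)}\Psi_l(T_l{\sf R}_zT_jF_j).
$$
Both terms on the right extend to the region under consideration, where they are $O((1+j+l)e^{-\delta(j+l)})$. Summing over $j$ and
$l$ proves the Lemma.

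\end{document}
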